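\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{setting}[theorem]{Main Setting}

\renewcommand{\P}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cR}{\mathcal{R}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\codim}{codim}
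\DeclareMathOperator{\OG}{OG}
\DeclareMathOperator{\SG}{SG}

\title[Algebraic hyperbolicity modulo low-degree curves]{Algebraic hyperbolicity modulo low-degree curves for very general hypersurfaces in homogeneous varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Mioranci showed that a very general hypersurface in a rational homogeneous variety of dimension $D\ge4$ is algebraically hyperbolic once its degree exceeds the anticanonical degree by $D-2$. We show that an excess of $8\sqrt D$ gives algebraic hyperbolicity outside the union of the rational and elliptic curves, and that all such curves then have degree less than $\sqrt D/3$. The order $\sqrt D$ is optimal. We also prove a version for arbitrary smooth projective ambient varieties.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $X$ be a complex projective variety with an ample divisor $H$, and let $Z\subset X$ be closed. We say that $X$ is \emph{algebraically hyperbolic modulo $Z$} if there is an $\epsilon>0$ with
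\[ 2g(C)-2\ge\epsilon\,(H\cdot C) \]
for all integral curves $C\subset X$ not contained in $Z$. Here and below, genus means geometric genus. When $Z$ is empty, this is Demailly's \emph{algebraic hyperbolicity} \cite{Dem97}. The set $Z$ must contain every rational or elliptic curve. We show that nothing else has to be removed from a very general hypersurface in a homogeneous variety, in a range of degrees that extends far below the point where lines appear.

The expected statement is the following algebraic form of the conjectures of Green--Griffiths and Lang \cite{GG80,Lan86}.

\begin{conjecture}\label{conj}
A smooth projective variety of general type is algebraically hyperbolic modulo a proper closed subset.
\end{conjecture}

A very general hypersurface of degree $d\ge\max\{5,2n-2\}$ in $\P^n$ is algebraically hyperbolic. This is the outcome of work by Clemens \cite{Cle86}, Ein \cite{Ein88}, Xu \cite{Xu94}, Voisin \cite{Voi96}, Pacienza \cite{Pac04}, Clemens and Ran \cite{ClR04}, Coskun and Riedl \cite{CR19}, Yeong \cite{Yeo25}, and Lou and Zhao \cite{LZ26}, who recently settled the sextic threefold. In lower degree there are lines. Riedl and Yang \cite{RY20} showed that they are the only rational curves when $d\ge(3n+1)/2$; see \cite{Abe23,CR22} for refinements and \cite{BP26} for complete intersections.

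Mioranci \cite{Mio26}, building on \cite{CR23,Yeo25}, extended the theory to rational homogeneous varieties. We use essentially his notation.

\begin{setting}\label{setting}
Let $A$ be a rational homogeneous variety of dimension $D\ge3$, embedded in $\P^{N_1}\times\dots\times\P^{N_m}$ by complete linear systems $|H_1|,\dots,|H_m|$. Suppose that $K_A=\sum a_iH_i$ with all $a_i\le0$. For instance, the $H_i$ may be the generators of the nef cone. Degrees of curves are taken with respect to $H=\sum H_i$. Let $X\subset A$ be a very general hypersurface of degree $(d_1,\dots,d_m)$, and put $d=\max d_i$.
\end{setting}

Take the $H_i$ to be the generators of the nef cone. The main theorem of \cite{Mio26} says that $X$ is algebraically hyperbolic if $D\ge4$ and $d_i\ge D-a_i-2$ for all $i$, and that $X$ contains lines if $d_i\le D-a_i-4$ for some $i$. Mioranci conjectured that $d_i\ge D-a_i-3$ is enough when $D\ge5$. Kwon and Seo \cite{KS26} proved this when $A$ has Picard number one and corresponds to a long root. Day and Raha \cite{DR25} treated higher codimension. In all the results above, the excess $d_i+a_i$ over the anticanonical degree grows linearly with the dimension. Our main result replaces it by a square root.

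\begin{theorem}\label{main}
In Main Setting~\ref{setting}, suppose that $d_i\ge8\sqrt D-a_i$ for all $i$.
\begin{enumerate}
\item Every curve $C\subset X$ of genus $g\le1$ has degree $e<\sqrt D/3$ and satisfies
\[ K_X\cdot C\le D-4+2g+\binom{e-1}2. \]
The union $Z$ of these curves is a proper closed subset of $X$.
\item $X$ is algebraically hyperbolic modulo $Z$.
\item The curves of degree less than $\sqrt D/3$ sweep out a proper closed subset of $X$, and every curve $C$ not contained in it satisfies $\deg C\le d\,(g(C)-1)$.
\end{enumerate}
\end{theorem}

In particular, in this range $X$ is algebraically hyperbolic if and only if it has no rational or elliptic curves. The bound is optimal up to the constant: if $8\sqrt D$ is replaced by $\sqrt{2D}-6$, then $X$ may contain rational curves of every degree (Example~\ref{sharp}). A variant of the proof gives a better bound in moderate dimension.

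\begin{theorem}\label{lines}
In Main Setting~\ref{setting}, suppose that $d_i\ge D/2+\sqrt D-a_i$ for all $i$. Then every curve of genus at most $1$ on $X$ is a line, and every curve $C$ not contained in the union of the lines satisfies $\deg C\le d\,(g(C)-1)$.
\end{theorem}

For $D\ge14$, this contains the hyperbolicity statement of \cite{Mio26} and its conjectured sharpening. For $D\le13$ we do not improve on Mioranci's degree bound. Homogeneity can be dropped at the cost of a less explicit exceptional set.

\begin{theorem}\label{general}
Let $A\subset\P^{N_1}\times\dots\times\P^{N_m}$ be any smooth projective variety of dimension $D\ge3$, with hyperplane classes $H_i$. Let $k=\min\{8\sqrt D,\,D/2+\sqrt D\}$. Suppose that $d_i\ge k$ for all $i$ and that $K_A+\sum(d_i-k)H_i$ is pseudo-effective. Then the intersection of $A$ with a very general hypersurface of degree $(d_1,\dots,d_m)$ is algebraically hyperbolic modulo a proper closed subset.
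\end{theorem}

For the classical examples, the bounds of \cite{Mio26} can be quadratic in the dimension $n$ of the underlying vector space. Ours are linear.

\begin{corollary}\label{examples}
The conclusions of Theorem~\ref{main} hold for very general hypersurfaces of degree at least $5n$ in $G(k,n)$, $\OG(k,n)$ and $\SG(k,n)$, and for those with all $d_i\ge7n$ in a flag variety $F(k_1,\dots,k_m;n)$, whenever these varieties have dimension at least $3$.
\end{corollary}

We start from the variational method of Clemens, Ein and Voisin, and use generic multiplication maps as in \cite{Cle03,ClR04}. The scroll method of \cite{ClR04,CR19,CR23} attaches a moving linear space to a curve $C$ with negative normal bundle. We attach instead a moving \emph{curve} of small degree. The main new estimate, Proposition~\ref{height}, bounds the degree of the surface it sweeps out by $g(C)-1$. It plays a term quadratic in the excess against losses linear in $D$, which accounts for the square root. To pass from (3) to (2) in Theorem~\ref{main}, we use a height inequality for fibered surfaces, an idea due in this context to Lou and Zhao \cite{LZ26}.

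\subsection*{Organization of the paper}
Section~\ref{sec2} relates the genus of a curve to its normal bundle and proves a lemma on linear systems. Section~\ref{sec3} constructs the scrolls and bounds their degree. Section~\ref{sec4} identifies the exceptional set, completes the proofs, and discusses the range that remains open. Section~\ref{sec5} contains the examples.

\section{Preliminaries}\label{sec2}

\subsection{Setup}\label{setup}
Unless stated otherwise, $A$ is any smooth closed subvariety of dimension $D\ge3$ in $\P=\prod\P^{N_i}$. On $\P$ we put
\[ H=\sum H_i,\qquad L=\sum d_iH_i,\qquad S_v=H^0(\P,vH),\qquad V=H^0(\P,L). \]
Choose a countable algebraically closed field $k_0\subset\CC$ over which $A$ is defined. Let $X=A\cap\{F=0\}$, where the coefficients of $F\in V$ are algebraically independent over $k_0$. In Main Setting~\ref{setting}, the map $V\to H^0(A,L)$ is onto because its target is an irreducible representation. So $X$ is then very general in the complete linear system.

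We express the usual deformation argument through derivations. Choose derivations $\partial_v$ of $\CC$ over $k_0$, depending linearly on $v\in V$, such that $\partial_v$ applied to the coefficients of $F$ gives $v$.

Let $\phi\colon Y\to Y'$ be a morphism of smooth complex varieties, with $Y'$ defined over $k_0$. Write $N_\phi$ for the cokernel of $T_Y\to\phi^*T_{Y'}$ modulo torsion. A derivation $\partial$ of $\CC$ over $k_0$ extends locally to $\cO_Y$, uniquely up to a vector field. Applying the extension to pullbacks of functions defined over $k_0$ gives a local section of $\phi^*T_{Y'}$. We obtain a global section
\[ \nu_\phi(\partial)\in H^0(Y,N_\phi). \]
By construction, these sections are compatible with composing $\phi$ with a map $Y'\to Y''$ defined over $k_0$. If $s\colon C\to Y$ is a map from a smooth curve, then $\nu_{\phi s}(\partial)$ maps to $s^*\nu_\phi(\partial)$ at the generic point of $C$.

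From now on, $p\colon C\to X\subset\P$ is the normalization of an integral curve of genus $g$ and degree $e=H\cdot C$. We also write $C$ for its image. Put $\KK=\CC(C)$. We view $p$ as a $\KK$-point of $\P$, and use the subscript $\KK$ for generic fibers and extension of scalars.

Let $E\subset N_p$ be the subsheaf generated by the sections $\nu_p(\partial_v)$. They are tangent to $A$, so $\rk E\le D-1$. Differentiating $F(p)=0$ gives $v(p)+dF(\nu_p(\partial_v))=0$. Thus evaluation factors through surjections
\begin{equation}\label{factor}
V\otimes\cO_C\longrightarrow E\xrightarrow{\,-dF\,}p^*L.
\end{equation}
Let $N$ be the kernel of the second map. It is a vector bundle of rank at most $D-2$.

\subsection{The degree of the normal bundle}
We will often use that a generically globally generated sheaf on a curve has non-negative degree. Hence its degree is at least that of any of its subsheaves.

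\begin{lemma}[cf.\ {\cite[Lemma 2.2]{CR23}}]\label{genus}
If $A$ is homogeneous, then $2g-2\ge K_X\cdot C+\deg N$.
\end{lemma}
\begin{proof}
The normal sheaf of $C\to A$, modulo torsion, is globally generated, contains $E$, and has degree at most $2g-2-K_A\cdot C$. Moreover, $\deg E=\deg N+L\cdot C$.
\end{proof}

The next lemma is needed only for Theorem~\ref{general}.

\begin{lemma}\label{genus2}
Let $L_0$ be an ample $\mathbb Q$-divisor on $A$ with $K_A+L_0$ pseudo-effective. There is a proper closed subset $W\subset A$, independent of $F$, such that $2g-2\ge(L-L_0)\cdot C+\deg N$ whenever $C\not\subset W$.
\end{lemma}
\begin{proof}
The Fujita invariant of a polarized variety $(Y,L_0)$ is the least $t$ such that $K+tL_0$ is pseudo-effective on a resolution of $Y$. By \cite{HJ17}, in a smooth uniruled variety with an ample $\mathbb Q$-divisor, the subvarieties whose Fujita invariant exceeds that of the ambient variety lie in a proper closed subset. Apply this to $(A\times\P^1,L_0\boxtimes\cO(2))$, whose invariant is $1$, and to its subvarieties $A'\times\P^1$. We get $W\subsetneq A$ such that $K_Y+L_0$ is pseudo-effective on any resolution $Y$ of any subvariety $A'\not\subset W$.

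Let $A'$ be the smallest subvariety defined over $k_0$ that contains $C$, and choose $Y$ over $k_0$. Then $C$ lifts to $Y$ and lies in no divisor defined over $k_0$. So $(K_Y+L_0)\cdot C\ge0$. Every $k_0$-derivation of $k_0(Y)$ into $\KK$ extends to $\KK$. Hence the sections $\nu(\partial)$, for all $\partial$, generically generate the normal sheaf of $C\to Y$. As before, $\deg E\le2g-2-K_Y\cdot C\le2g-2+L_0\cdot C$.
\end{proof}

Let $M_v$ be the kernel of $S_v\otimes\cO_C\to p^*\cO(vH)$. It has degree $-ve$, and its subsheaves have non-positive degree. Hence, for a vector bundle $Q$,
\begin{equation}\label{mukai}
\textstyle\bigoplus_jM_{v_j}\to Q\ \text{ generically surjective}\quad\Longrightarrow\quad\deg Q\ge-\sum_jv_je.
\end{equation}

Given $\eta>0$, let $N^+$ be the part of the Harder--Narasimhan filtration of $N$ with slopes at least $-\eta$. Put $Q=N/N^+$ and $\bar E=E/N^+$, so that $Q$ is the kernel of $\bar E\to p^*L$. Then
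\begin{equation}\label{negative}
\text{every nonzero subsheaf of $Q$ has slope less than $-\eta$.}
\end{equation}
Multiplication by $\sigma\in H^0(\P,L-vH)$, followed by \eqref{factor}, gives a map
\[ m_\sigma\colon S_v\otimes\cO_C\longrightarrow\bar E \]
which sends $M_v$ to $Q$.

\subsection{Linear systems with finite base locus}
We use two known results on forms in a polynomial ring.
\begin{itemize}
\item (Macaulay; see \cite{Gre89}.) If a homogeneous ideal has codimension $b\le v$ in degree $v$, then it has codimension at most $b$ in all higher degrees.
\item (Green \cite{Gre88}.) A base-point-free space of forms of degree $u$ and codimension $b$ generates all forms of degree $u+b$.
\end{itemize}
The first extends to graded submodules of a free module generated in degree $0$, by filtering the free module with rank one quotients. The next proof begins with a variant of the hyperplane restriction theorem of \cite{Gre89}.

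\begin{lemma}\label{finite}
Let $u\ge2$ and $c\ge0$ be integers with $u+c\le d_i$ for all $i$. Let $R\subset(S_u)_\KK$ be a subspace with finite base locus in $\P_\KK$ and
\[ \codim R<\sum_{v=0}^u\min(v+1,c+1). \]
Write $(R)\subset V_\KK$ for the subspace spanned by the multiples of $R$. Then there is a form $\sigma'\in H^0(\P,L-(u+c)H)$ with $\sigma'(p)\ne0$ and $V_\KK=(R)+\sigma'(S_{u+c})_\KK$.
\end{lemma}
\begin{proof}
We work over $\KK$ and drop the subscript. Fix $i$ and write $S_u=\Sym^uW_i\otimes U$, where $W_i$ is the space of linear forms on $\P^{N_i}$. For a general $w\in W_i$, filter $S_u$ by the subspaces $G_v=w^{u-v}\Sym^vW_i\otimes U$, for $0\le v\le u$. Let $J_v$ be the image of $R\cap G_v$ in
\[ G_v/G_{v-1}=\Sym^v(W_i/w)\otimes U, \]
and let $b_v$ be its codimension. Then $\sum b_v=\codim R$.

Since $w$ is general, each element $w^{u-v}P$ of $R\cap G_v$ deforms with $w$. Differentiating in a direction $y\in W_i$ gives an element $w^{u-v-1}((u-v)yP+wP')$ of $R$. So $W_iJ_v\subset J_{v+1}$ for $v<u$. By Macaulay's theorem, $b_v\ge\min(v+1,b_u)$ for all $v$. The hypothesis now forces $b_u\le c$.

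Thus $R+G_{u-1}$ has codimension at most $c$. It has no base point, since $w$ vanishes at no base point of $R$. Its preimage in $\Sym^uS_1$ has none either, since the Segre variety is cut out by quadrics. By Green's theorem, the ideal generated by $R$ and $w$ contains $S_{u+c}$. Hence it contains every form whose degrees are all at least $u+c$.

Choose such an element $w_i$ for each $i$, with complex coefficients and $w_i(p)\ne0$. Modulo the ideal of $R$, we may divide any form in $V$ successively by the $w_i$ until all its degrees equal $u+c$. Take $\sigma'=\prod w_i^{d_i-u-c}$.
\end{proof}

\section{Scroll method with curved fibers}\label{sec3}

\begin{definition}
A \emph{scroll} over $C$ is an integral curve $\Gamma\subset\P_\KK$. Let $\Sigma_0\subset\P\times C$ be its closure. The \emph{fiber degree} of the scroll is $\delta=H\cdot\Gamma$, and its \emph{height} is $h=H^2\cdot\Sigma_0$. It \emph{passes through $C$} if $p\in\Gamma$.
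\end{definition}

If a scroll through $C$ has height $0$, then $\Sigma_0$ maps onto an irreducible curve in $\P$, which must be the image of $C$. In that case $e=\delta$.

We study a scroll through a plane projection. Three general forms $x,y,z\in S_1$ have no common zero on $\Sigma_0$ or on $C$. They give a finite birational map from $\Sigma_0$ onto an integral divisor in $\P^2\times C$. The equation $f$ of this divisor is a ternary form of degree $\delta$, with coefficients in a line bundle $B$ of degree $h$ on $C$. As the projection is general, $f(p)=0$ if and only if $p\in\Gamma$.

Let $S'_u$ be the space of ternary forms of degree $u$. It maps to $S_u$ by substituting $x,y,z$. For $u\ge\delta$, multiplication by $f$ gives an exact sequence of vector bundles
\begin{equation}\label{plane}
0\longrightarrow\cI=S'_{u-\delta}\otimes B^{-1}\longrightarrow S'_u\otimes\cO_C\longrightarrow\cF\longrightarrow0.
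\end{equation}
Here
\[ \beta:=\rk\cI=\binom{u-\delta+2}2,\qquad\deg\cF=\beta h,\qquad\rk\cF=\sum_{v=0}^u\min(v+1,\delta). \]

\begin{proposition}\label{height}
Let $\Gamma$ be a scroll of height $h>0$ having $p$ as a smooth point. Let $u\ge\delta$ and $\sigma\in H^0(\P,L-uH)$. Suppose that the kernel of $m_\sigma\colon(S'_u)_\KK\to\bar E_\KK$ is $\cI_\KK$, and that $e\ge\lambda uh$ for some $0\le\lambda\le1$. Then
\[ 2g-2\ge\bigl(\lambda(\beta-u)-2D+2\bigr)h. \]
\end{proposition}
\begin{proof}
Let $\pi\colon\Sigma\to C$ be a resolution of $\Sigma_0$. Since $p$ is a smooth point of $\Gamma$, it lifts to a section $s\colon C\to\Sigma$. Its image $C_0$ has $H\cdot C_0=e$. A general $\Delta\in|H|$ is a smooth irreducible curve of degree $\delta$ over $C$. Define the degree of a sheaf on $\Sigma$ to be $(c_1\cdot H)/\delta$. With this convention $\pi^*$ preserves degrees.

\textbf{Step 1: the normal sheaf of the surface.} Choose $D+1$ general forms in $S_1$ defined over $k_0$. They give a generically finite morphism $\phi\colon\Sigma\to\P^D$. The preimage of $E_\KK$ in the tangent space of $\P$ has dimension at most $D$. So we may assume that $E_\KK\to(N_{\phi s})_\KK$ is injective.

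The sheaf $N_\phi$ is globally generated of rank $D-2$. Adjunction on $\P^2\times C$, together with the effectivity of the conductor, gives
\[ K_\Sigma\cdot H\le(\delta-3)h+\delta(2g-2+h). \]
Since $c_1(N_\phi)\cdot H\le K_\Sigma\cdot H+(D+1)h$, we get
\[ \deg N_\phi\le2g-2+\Bigl(2+\frac{D-2}\delta\Bigr)h\le2g-2+Dh. \]
Let $\cR$ be the kernel of the map $S'_u\otimes\cO_\Sigma\to N_\phi$ given by $P\mapsto\nu_\phi(\partial_{\sigma P})$. Its image has degree at most $\deg N_\phi$, so
\begin{equation}\label{R}
-\deg\cR\le2g-2+Dh.
\end{equation}
We now bound $\deg\cR$ from above. Let $\cR_0=\cR\cap\pi^*\cI$, and let $\cR_1=\cR/\cR_0\subset\pi^*\cF$. The sheaf $\cR_0$ has rank at least $\beta-D+2$ and lies in a direct sum of copies of $\pi^*B^{-1}$. Hence
\begin{equation}\label{R0}
\deg\cR_0\le-(\beta-D+2)h.
\end{equation}

\textbf{Step 2: the saturation of $\cR_1$.} Let $\tau$ and $\theta$ be the rank and degree of the saturation of $\cR_1$ in $\pi^*\cF$. Since $\cF$ is globally generated, $\theta\le\beta h$.

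We also have $\theta\le\tau uh/\delta$. Indeed, let $\mu$ be the slope of the maximal destabilizing subbundle of $\cF$. This subbundle has nonzero image under the evaluation map $\pi^*\cF\to\cO_\Sigma(uH)$. Its pullback to $\Delta$ is semistable, so $\delta\mu\le uh$. Finally, restricting the saturation to $\Delta$ shows that $\theta\le\tau\mu$.

\textbf{Step 3: degeneration along the section.} At the generic point of $C_0$, the sheaf $N_\phi$ is free. Its fiber there is the quotient of $(N_{\phi s})_\KK$ by a one-dimensional subspace. By the compatibilities in Section~\ref{setup}, multiplication by $\sigma$ sends the fiber of $\cR$ into this subspace. So the image of the fiber of $\cR$ in $E_\KK$ has dimension at most $1$. By the hypothesis on $m_\sigma$, the same holds for its image in $\cF_\KK$.

The determinant of the inclusion of $\cR_1$ in its saturation therefore vanishes to order at least $\tau-1$ along $C_0$. If $\tau\ge1$, Step 2 gives
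\[ \deg\cR_1\le\theta-\frac{(\tau-1)e}\delta\le\theta-\frac{\lambda\tau uh}\delta+\lambda uh\le(1-\lambda)\beta h+\lambda uh. \]
The resulting bound is trivial if $\tau=0$. Adding \eqref{R0}, we obtain
\[ -\deg\cR\ge(\lambda(\beta-u)-D+2)h. \]
Comparison with \eqref{R} proves the proposition.
\end{proof}

We can now prove the main result of this section. Let $(k,c)$ be either of the pairs
\begin{equation}\label{pairs}
\text{(I)}\quad k=8\sqrt D,\ \ c=\lceil\sqrt D/3\rceil-1;\qquad\qquad\text{(II)}\quad k=D/2+\sqrt D,\ \ c=1.
\end{equation}

\begin{theorem}\label{scroll}
Suppose that $d_i\ge k$ for all $i$, and let $d=\max d_i$. Every curve $C$ on $X$ satisfies one of the following:
\begin{enumerate}
\item[(a)] $\deg N\ge-(k-2/d)e$;
\item[(b)] $e\le c$;
\item[(c)] there is a scroll through $C$ with fiber degree $\delta\le c$ and height $1\le h\le g-1$.
\end{enumerate}
\end{theorem}

\begin{proof}[Proof for the pair \textup{(I)}]
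Put $u=\lfloor\frac72\sqrt D\rfloor$, and define $Q$ and $\bar E$ using $\eta=2e/(u+3)$. We have $u\ge6$, hence $u\ge\frac67(u+1)>3\sqrt D$. Also,
\begin{equation}\label{sum}
\sum_{v=0}^u\min(v+1,c+1)=(c+1)\Bigl(u+1-\frac c2\Bigr)>\frac{\sqrt D}3\Bigl(\frac72-\frac16\Bigr)\sqrt D>D.
\end{equation}
Choose a general $\sigma\in H^0(\P,L-uH)$, and let $R$ be the kernel of $m_\sigma\colon(S_u)_\KK\to\bar E_\KK$. It has codimension at most $D-1$. Its elements vanish at $p$, because $\sigma(p)\ne0$.

\textbf{Case 1: the base locus of $R$ is finite.} The map $m_\sigma$ has maximal rank in the linear space of all maps $m_{\sigma_1}$ with $\sigma_1\in H^0(\P,L-uH)$. So every $m_{\sigma_1}$ sends $R$ into the image of $m_\sigma$; otherwise $m_\sigma+tm_{\sigma_1}$ would have larger rank for general $t$. In other words, $(R)$ maps into the image of $m_\sigma$.

By \eqref{sum} and Lemma~\ref{finite}, an element of $V_\KK$ vanishing at $p$ lies in $(R)+\sigma'(M_{u+c})_\KK$. It follows that
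\[ (m_\sigma,m_{\sigma'})\colon M_u\oplus M_{u+c}\longrightarrow Q \]
is generically surjective. By \eqref{mukai},
\[ -\deg N\le(2u+c)e+(D-2)\eta<\Bigl(7+\frac13+\frac47\Bigr)\sqrt D\,e=\Bigl(k-\frac2{21}\sqrt D\Bigr)e. \]
Since $d\sqrt D\ge8D>21$, alternative (a) holds.

\textbf{Case 2: the base locus of $R$ contains an integral curve $\Gamma$.} Choose a plane projection of $\Gamma$, with equation $f$. Every ternary form killed by $m_\sigma$ vanishes on $\Gamma$, and so is divisible by $f$.

We first show that $\Gamma$ passes through $C$. Let $M'$ be the kernel of $S'_u\otimes\cO_C\to p^*\cO(uH)$. It has rank $u(u+3)/2$ and degree $-ue$, hence slope $-\eta$. By \eqref{negative}, its maximal destabilizing subbundle $\cK$ is killed by $m_\sigma$. Therefore $\delta\le u$ and $\cK\subset\cI$. Comparing slopes gives $h\le\eta$.

Suppose that $f(p)\ne0$. Then $P\mapsto x^\delta P/f$ embeds $\cK\otimes B$ in $M'$. This bundle is semistable, with slope at least that of $\cK$, so it lands in $\cK$. Thus the nonzero finite-dimensional space $\cK_\KK$ is stable under multiplication by $x^\delta/f$. This is impossible, as that rational function is transcendental over $\KK$. Hence $p\in\Gamma$.

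Now $\cI\subset M'$ is semistable of slope $-h\ge-\eta$, so $m_\sigma$ kills it. Thus the kernel of $m_\sigma$ on ternary forms is exactly $\cI$, and $\cF$ embeds in $\bar E$. In particular, $\rk\cF\le D-1$. By \eqref{sum}, this gives $\delta\le c$. It also gives $\beta\ge\binom{u+2}2-D+1$, so that
\begin{equation}\label{beta}
\frac\beta u>\frac{\beta-u}u\ge\frac{u+1}2-\frac{D-2}u>\Bigl(\frac74-\frac13\Bigr)\sqrt D=\frac{17}{12}\sqrt D>\sqrt{2D}.
\end{equation}
The subsheaf $M'/\cI$ of $Q$ has negative degree, so
\begin{equation}\label{eh}
\beta h<ue.
\end{equation}

If $h=0$, then $e=\delta\le c$ and (b) holds. Assume that $h>0$. We claim that $p$ is a smooth point of the plane curve $f=0$, and hence of $\Gamma$. Otherwise a nonzero partial derivative of $f$ vanishes along the graph of $p$, but not on all of $\Sigma_0$. Intersecting its divisor with $H$ gives $e\le(2\delta-1)h$. This contradicts \eqref{beta} and \eqref{eh}, since $\delta<\sqrt D/3$.

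By \eqref{eh}, Proposition~\ref{height} applies with $\lambda=\beta/u^2\le1$. By \eqref{beta}, we have $\lambda(\beta-u)>2D$. So $2g-2\ge2h$, and (c) holds.
\end{proof}

\begin{proof}[Proof for the pair \textup{(II)}]
Put $u=\lceil2\sqrt D\rceil+1$, so that $\binom u2\ge2D$ and $(D-3+u)/2<k-\frac12$. Define $Q$ and $\bar E$ using $\eta=e/2$, and let $\rho=\rk Q$. The images of the multiplication maps $M_1\to Q$ generate $Q$. So $\rho$ of them generate it generically, and $\deg Q\ge-\rho e$ by \eqref{mukai}. If $\rho<u$, then
\[ -\deg N\le\rho e+(D-2-\rho)\frac e2\le\Bigl(k-\frac12\Bigr)e. \]
As $d\ge4$, this gives (a).

Assume that $\rho\ge u$. Then $u\le D-2$, which implies $u<k$. By \eqref{mukai} and \eqref{negative}, each multiplication map $M_1\to Q$ has rank at most $1$. A linear space of maps of rank at most $1$ has a common image line or a common kernel hyperplane. Since $\rho\ge2$, there is a common kernel $\Lambda\subset(M_1)_\KK$, as in \cite{Cle03}. It defines a line $\Gamma$ through $p$ in the ambient space of the Segre embedding of $\P_\KK$.

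This line lies in $\P_\KK$. Otherwise some quadric containing $\P_\KK$ does not contain it, so $\Lambda\cdot(S_1)_\KK$ has codimension at most $2$ in $(S_2)_\KK$ and finite base locus. Lemma~\ref{finite}, with its parameters $(u,c)$ equal to $(2,0)$, would give $\rk\bar E\le2$. This contradicts $\rho\ge2$.

So $\Gamma$ is a line in one factor, say the $i$-th, and $\bar E_\KK$ is a quotient of the space $H^0(\Gamma,L)$ of binary forms of degree $d_i$. The kernel has dimension $d_i-\rho\le d_i-u$. By the nonvanishing of the Wronskian, no nonzero element of this kernel vanishes to order $d_i-u$ at a general point of $\Gamma$. Hence multiplication by a general $\sigma\in H^0(\P,L-uH)$ embeds $H^0(\Gamma,uH)=\cF_\KK$ in $\bar E_\KK$.

The kernel of $\cF\to p^*\cO(uH)$ is then a subsheaf of $Q$, of rank $u$ and degree $\binom{u+1}2h-ue$. By \eqref{negative}, $e>(u+1)h$. If $h=0$, then $e=1$ and (b) holds. Otherwise Proposition~\ref{height} applies with $\lambda=1$ and $\beta-u=\binom u2\ge2D$. It gives (c).
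\end{proof}

\section{Rational and elliptic curves in hypersurfaces}\label{sec4}

We first record which curves of low degree can occur.

\begin{lemma}\label{count}
If $A$ is homogeneous and $e\le d_i$ for all $i$, then $K_X\cdot C\le D-4+2g+\binom{e-1}2$.
\end{lemma}
\begin{proof}
A general plane projection shows that the restriction of $S_e$ to $C$ has dimension at least $\binom{e+2}2-1=e^2+1-\binom{e-1}2$. Now raise the degrees one at a time, from $eH$ to $L$. A general member of $|H_i|$ meets $C$ in $H_i\cdot C\le e$ distinct points, and these impose independent conditions on the forms in question. So raising the $i$-th degree increases the dimension by at least $H_i\cdot C$. By \eqref{factor},
\[ L\cdot C+1-\binom{e-1}2\le h^0(E). \]
As $E$ is globally generated, $h^0(E)\le\deg E+\rk E\le2g-2-K_A\cdot C+D-1$.
\end{proof}

Next we treat the curves in alternative (c). The following lemma is a general form of the argument of Lou and Zhao \cite{LZ26} for plane sections of a sextic threefold. It rests on Tan's height inequality \cite{Tan95} (see also \cite[Section 2.3]{LZ26}). Let $S\to C$ be a relatively minimal semistable fibration of genus $\gamma\ge2$ over a curve of genus $g\ge2$, with at most $n$ singular fibers. Then every section $C_0$ satisfies
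\begin{equation}\label{tan}
K_{S/C}\cdot C_0\le(2\gamma-1)(2g-2+n).
\end{equation}

Let $Z'_c$ be the union of the curves of degree at most $c$ on $X$, and let $Z_c$ be the union of those among them of genus at most $1$. Both are closed, since the Chow variety is proper and the genus of a component does not go up under specialization.

\begin{lemma}\label{mordell}
There is a constant $\kappa$, depending only on $X$ and $c$, with the following property. If $C\not\subset Z_c$ has genus $g\ge2$, and a scroll of fiber degree at most $c$ and height $h$ passes through $C$, then $e\le\kappa(g-1+h)$.
\end{lemma}
\begin{proof}
Let $\cB$ be the Chow variety of one-cycles of degree at most $c$ in $\P$, embedded by Chow forms. Let $I\subset X\times\cB$ be the incidence correspondence. Its fibers over $\cB$ have dimension at most $1$. The scroll gives a map $C\to\cB$ of degree $h$, and hence a map $C\to I$. By Noetherian induction, it suffices to fix an irreducible closed $Y\subset I$ and to prove the bound for curves that map to $Y$ and meet a suitable dense open subset. Let $\xi$ be the pullback of $\cO_\cB(1)$.

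If $Y$ is generically finite over its image in $\cB$, then $\xi$ is big on $Y$. So $\kappa\xi-H$ is effective for some $\kappa$, and we are done. Otherwise, replace $Y$ by a resolution and take the Stein factorization $Y\to\cB'$. Its general fiber is a smooth curve, of genus $\gamma$ say. If $\gamma\le1$, then $Y$ maps into $Z_c$ and there is nothing to prove.

Assume that $\gamma\ge2$. The fibration is smooth outside a divisor of class $b\xi$ on $\cB'$, for some $b$. After blowing up $Y$ over this divisor, we have a moduli map $Y\to\overline M_{\gamma,1}$. Let $\omega$ be the pullback of the relative dualizing class of $\overline{\mathcal M}_{\gamma,1}\to\overline{\mathcal M}_\gamma$. It has positive degree on the general fiber, so $\omega+b'\xi$ is big for large $b'$. Hence, for a constant $\kappa'$ and all $C$ meeting a dense open subset,
\[ e\le\kappa'(\omega\cdot C+b'h). \]

The fibration pulls back to a family of curves over $C$ with a section, smooth away from a set of $n\le bh$ points. Adding a level $3$ structure gives a finite cover of $C$, \'etale away from these points, over which the family has a semistable model. This cover multiplies both $\omega\cdot C$ and $2g-2+n$ by its degree. So \eqref{tan} gives $\omega\cdot C\le(2\gamma-1)(2g-2+bh)$, and the lemma follows.
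\end{proof}

\begin{proof}[Proof of Theorems~\ref{main} and~\ref{lines}]
Use the pair (I) in \eqref{pairs} for Theorem~\ref{main} and the pair (II) for Theorem~\ref{lines}. In both cases $d_i\ge k$, and $K_X-kH$ is nef.

The set $Z'_c$ is not all of $X$. Indeed, a general member of a covering family of curves has $2g-2\ge K_X\cdot C\ge ke$, whereas $2g-2\le e(e-3)$ for every curve, and $c<k$.

Apply Theorem~\ref{scroll} to a curve $C$. In alternative (a), Lemma~\ref{genus} gives $e\le d(g-1)$. In alternative (c), we have $g\ge2$. So every curve of genus at most $1$ is in alternative (b), and $Z=Z_c$. With Lemma~\ref{count}, this proves the assertions on rational and elliptic curves.

Suppose that $C\not\subset Z$. In alternative (b), we have $e\le c\le c(g-1)$. In alternative (c), Lemma~\ref{mordell} gives $e\le2\kappa(g-1)$. Thus $X$ is algebraically hyperbolic modulo $Z$.

Finally, suppose that $C\not\subset Z'_c$. Only alternative (c) needs attention. The surface $\Sigma_0$ does not map into $X$, for otherwise its fibers would put $C$ in $Z'_c$. In the embedding by $|H|$, the variety $A$ is cut out by quadrics \cite{Ram87}. So $X$ is cut out in $\P$ by forms in $S_d$. One of them vanishes on $C$ but not on $\Sigma_0$. Intersecting its divisor with $H$ gives $e\le dh\le d(g-1)$.
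\end{proof}

If $d_i\ge D-a_i-3$ for all $i$, then $X$ has no lines, by Lemma~\ref{count}. As $D-3\ge D/2+\sqrt D$ for $D\ge14$, Theorem~\ref{lines} then shows that $X$ is algebraically hyperbolic, as claimed in the introduction.

\begin{proof}[Proof of Theorem~\ref{general}]
Use the pair in \eqref{pairs} with the smaller $k$. Choose a rational number $t$ with $k-2/d<t<k$. Then $L_0=L-tH$ is ample and $K_A+L_0$ is pseudo-effective. Let $W$ be given by Lemma~\ref{genus2}. A very general $X$ is not contained in $W$. It is of general type, since $K_A+L$ is big, so $Z_c\ne X$.

Let $C\not\subset W\cup Z_c$. In alternative (a) of Theorem~\ref{scroll}, we have
\[ 2g-2\ge te+\deg N\ge(t-k+2/d)e. \]
Alternatives (b) and (c) give $e\le c(g-1)$ and $e\le2\kappa(g-1)$, as above. So $X$ is algebraically hyperbolic modulo $(W\cap X)\cup Z_c$.
\end{proof}

The order of the bound in Theorem~\ref{main} cannot be lowered.

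\begin{example}\label{sharp}
Let $D\ge8$ and $A=\P^2\times\P^{D-2}$. Take $d_1=\lfloor\sqrt{2D}\rfloor-2$, with $d_2$ arbitrarily large. Then $d_1+a_1>\sqrt{2D}-6$. As a form on $\P^2$, the equation of $X$ has $\binom{d_1+2}2\le D-2$ coefficients. These are forms on $\P^{D-2}$, so they have a common zero. Thus $X$ contains a plane, and hence rational curves of every degree.
\end{example}

\begin{remark}
The best asymptotic constant in Theorem~\ref{main} thus lies between $\sqrt2$ and $8$. We do not determine it. Nor do we prove Conjecture~\ref{conj} in the whole range $d_i>-a_i$ where $X$ is of general type. That range contains problems of a different nature. For large $D$, a Zariski-general quintic surface is a fiber of a very general hypersurface of degree $(5,d_2)$ in $\P^3\times\P^{D-3}$. The conjecture for this hypersurface would give finiteness of the rational and elliptic curves on every quintic surface in a Zariski-open set.
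\end{remark}

\section{Examples}\label{sec5}

We now prove Corollary~\ref{examples}, with more precise bounds. The dimensions and canonical classes are those computed in \cite[Section 5]{Mio26}. We assume throughout that $D\ge3$.

\subsection{Grassmannians}
For $A=G(k,n)$, we have $D=k(n-k)\le n^2/4$ and $K_A=-nH$. Theorem~\ref{main} applies when
\[ d\ge n+8\sqrt{k(n-k)}, \]
and in particular when $d\ge5n$. For $G(50,100)$ this reads $d\ge500$, while the bound of \cite{Mio26} is $d\ge2598$. For $G(5,10)$, Theorem~\ref{lines} applies when $d\ge28$, while the bound of \cite{Mio26} is $d\ge33$.

\subsection{Products of Grassmannians}
For $A=\prod G(k_i,n_i)$, we have $a_i=-n_i$. Theorem~\ref{main} applies when $d_i\ge n_i+8\bigl(\sum_jk_j(n_j-k_j)\bigr)^{1/2}$ for all $i$.

\subsection{Orthogonal and symplectic Grassmannians}
Let $H$ be the Pl\"ucker class. For $\OG(k,n)$, or one of its components if $n=2k$, we have $D=k(2n-3k-1)/2$ and $K_A=-(n-k-1)H$. For $\SG(k,n)$, we have $D=k(2n-3k+1)/2$ and $K_A=-(n-k+1)H$. Theorem~\ref{main} applies when $d\ge n-k-1+8\sqrt D$ and $d\ge n-k+1+8\sqrt D$, respectively. In both cases $D\le n^2/4$, so $d\ge5n$ suffices.

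\subsection{Flag varieties}
Let $A=F(k_1,\dots,k_m;n)$, with $k_0=0$ and $k_{m+1}=n$. Then $D=\sum k_i(k_{i+1}-k_i)\le n^2/2$ and $a_i=-(k_{i+1}-k_{i-1})$. Theorem~\ref{main} applies when $d_i\ge k_{i+1}-k_{i-1}+8\sqrt D$ for all $i$. Since $1+4\sqrt2<7$, it is enough that all $d_i\ge7n$.

\end{document}
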